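\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[A subconvex bound for symmetric square $L$-functions]{An explicit subconvex bound for symmetric square $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic newform of square-free level $M$ whose nebentypus has no local component of order two. We prove that
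$$
L\left(\tfrac12,\Sym^2 f\right)\ll M^{\frac12-\frac1{64}+\eps},
$$
where the implied constant depends on $\eps$ and on the weight alone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a holomorphic newform of weight $\kappa\geq 2$, square-free level $M$ and nebentypus $\chi$. We normalize its Hecke eigenvalues so that Deligne's bound reads $|\lambda_f(n)|\leq d(n)$. For $\Re s>1$ put
$$
L(s,\Sym^2 f)=L(2s,\chi^2)\sum_{n=1}^\infty\frac{\lambda_f(n^2)}{n^s},
$$
where $\chi^2$ is taken modulo $M$. We assume throughout that
\begin{equation}\label{hyp}
\chi\ \text{and}\ \chi^2\ \text{have the same conductor.}
\end{equation}
The trivial character is allowed, and for prime $M$ only the Legendre symbol is excluded. By Gelbart and Jacquet \cite{GJ}, the series is then the $L$-function of a cusp form on $GL(3)$ of conductor $M^2$. The convexity bound on the critical line is therefore $M^{1/2+\eps}$, while the Lindel\"of hypothesis predicts $M^\eps$.

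In degrees one and two the convexity bound in the level aspect was broken by Burgess \cite{Bu}, by Duke, Friedlander and Iwaniec \cite{DFI}, and in general by Michel and Venkatesh \cite{MV}. For the symmetric square with trivial $\chi$, the second moment bound of Iwaniec and Michel \cite{IM} recovers convexity, and the method of Soundararajan \cite{So} gains a power of $\log M$. Dasaratharaman and Munshi \cite{DM} save a power of $|t|$ at $1/2+it$ and keep the convexity exponent in the level. Mitra \cite{Mi} has recently saved the power $1/168$ of the conductor for certain forms of level $p^2$ and non-trivial nebentypus. For those forms the symmetric square has conductor $p^3$, so the conductor does not drop.

Our starting point is Munshi's preprint \cite{Mu}. Its main theorem states that $L(1/2,\Sym^2f)\ll p^{1/2-\delta}$ for prime level $p$ and trivial nebentypus. The exponent is not computed there, although $\delta=1/10000$ is suggested. We prove the following.

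\begin{theorem}\label{mthm}
Let $f$ be a holomorphic newform of weight $\kappa\geq2$, square-free level $M$ and nebentypus satisfying \eqref{hyp}. For $T\geq1$, real $|t|\leq T$ and $\eps>0$ we have
$$
L\left(\tfrac12+it,\Sym^2 f\right)\ll_{\kappa,T,\eps}M^{\frac12-\frac1{64}+\eps}.
$$
\end{theorem}

In terms of the conductor the exponent is $1/4-1/128$. The proof is independent of \cite{Mu}. (That paper uses the root number of $\Sym^2g$ for forms $g$ of primitive nebentypus $\psi$, and writes it with the square $g_\psi^2$ of a Gauss sum. The local parameters $1,\psi,\psi^2$ give $g_\psi g_{\psi^2}$, and we do not see how to carry out the argument with this value.)

We realize the fourth power of the $L$-value as a $GL(4)\times GL(3)$ period of an Eisenstein series, and we amplify the Eisenstein series. Amplification comes from \cite{DFI} and \cite{IS}. We use it, as Bourgain and Lindenstrauss \cite{BL} did, to show that a Hecke eigenfunction cannot concentrate. The prototype on $GL(2)\times GL(1)$ is the work of Bykovskii \cite{By} and of Blomer and Harcos \cite{BH}. In higher rank the amplification of such periods is due to Nelson \cite{N2}, Marshall \cite{Ma}, Hu and Nelson \cite{HN} and Yang \cite{Ya}, and Eisenstein series were brought in to reach standard $L$-functions in \cite{N3} and \cite{HN2}. The subconvex bounds in these higher rank works require that the conductor does not drop. Here it does drop. What makes the method work nevertheless is that the Eisenstein series can be taken in a representation of $GL_4(\F_p)$ of dimension about $p^4$, in place of the generic $p^6$.

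The natural goal for this period is the Burgess exponent $3/8$, which corresponds to a sharp bound for the eighth moment over the $GL(3)$ family. We do not reach it, and Section~\ref{sec-sketch} shows where the loss occurs. Nor do we track the dependence on $\kappa$ and $T$ or treat twists, as one would have to do in order to apply Nelson's reduction \cite{N1} of quantum unique ergodicity in the level aspect.

\section{The set up}\label{sec-setup}

Let $G=GL_4$, and embed $H=GL_3$ in it by $h\mapsto\diag(h,1)$. Put $\Gamma=G(\Z)$ and $\Gamma'=H(\Z)$. In $GL_n$ we write $U_n$ for the upper unipotent group, $\delta_n$ for the modulus character of the Borel subgroup and $w_n$ for the long Weyl element. Let $\psi$ be the standard character of $\Q\backslash\A$. The groups $GL_n(\Z_p)$ and $U_n(\Z_p)$ have volume one. Implied constants may depend on $\kappa,T,\eps$, and we may suppose that $M$ is large.

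View $\chi$ as the central character of the representation generated by $f$, and put $\eta=\chi^{-2}$. Let $\pi$ be the symmetric square lift to $H(\A)$. It is tempered at every place, $\pi_\infty$ depends only on $\kappa$, and $\tilde\pi=\pi\otimes\eta$. At $p\mid M$ there are two cases.
\begin{itemize}
\item[(i)] $\chi_p$ is unramified, and $\pi_p$ is an unramified twist of the Steinberg representation.
\item[(ii)] $\pi_p$ is induced from three unitary characters whose restrictions to $\Z_p^\times$ are $1,\chi_p,\chi_p^2$. These are distinct by \eqref{hyp}.
\end{itemize}
No local component of $f$ is fixed by a ramified quadratic twist. So $f$ is not dihedral, and $\pi$ is cuspidal.

On the Whittaker model of a unitary generic representation of $GL_n(\Q_p)$ we use the norm
\begin{equation}\label{kir}
|W|^2=\int_{U_{n-1}\backslash GL_{n-1}}|W(\diag(g,1))|^2\dd g .
\end{equation}
It is invariant \cite{Be}. It is preserved by $W\mapsto\widetilde W$, where $\widetilde W(g)=W(w_n\,{}^tg^{-1})$. For a unitary principal series, with the norm of $L^2(GL_n(\Z_p))$, the Jacquet integral
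$$
W_x(g)=\int_{U_n}x(w_nug)\overline{\psi(u)}\dd u
$$
satisfies
\begin{equation}\label{isom}
|W_x|^2=\zeta_p(1)^n\zeta_p(n)^{-1}|x|^2 .
\end{equation}
For the last two facts see \cite[Appendix~A]{FLO}. The constant in \eqref{isom} does not depend on the inducing character, and can be read off from a spherical vector.

For $p\mid M$ let $V_p'$ be the space of vectors in the $\bar\psi$-Whittaker model of $\pi_p$ which are fixed by the principal congruence subgroup of level $p$. It is an irreducible generic representation of $H(\F_p)$.

For $t\in\R^4$ let $\Pi_t$ be the representation of $G(\A)$ induced from the characters $\omega_j|\cdot|^{it_j}$, where
$$
(\omega_1,\omega_2,\omega_3,\omega_4)=(1,\eta,1,\eta).
$$
We realize it on functions on the maximal compact subgroup, so that the space does not depend on $t$. The local Rankin--Selberg integral is
$$
Z_v(t,s;x\otimes W')=\int_{U_3\backslash H}W_x(h)W'(h)|\det h|^s\dd h .
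$$
The following choice of local vectors is made in Section~\ref{sec-local}.

\begin{proposition}\label{prop-local}
For $p\mid M$ there are a $G(\Z_p)$-stable subspace $V_p\subset\Pi_{t,p}$, on which the group acts through $G(\F_p)$, and an $H(\Z_p)$-invariant unit vector $b_p\in V_p\otimes V'_p$. Both are independent of $t$, and they have the following properties.
\begin{itemize}
\item[(a)] We have $\dim V_p\leq(p^2+1)(p^2+p+1)$. No character of $U_4(\F_p)$ which is non-trivial on two adjacent simple root groups occurs in $V_p$.
\item[(b)] We have
$$
Z_p(t,s;b_p)=\beta_p(t)\,p^{4s}L(\tfrac12+s,\Pi_{t,p}\times\pi_p),\qquad|\beta_p(t)|\gg|j_p(t)|.
$$
Here $j_p$ is a polynomial of degree $O(1)$ in the three variables $p^{i(t_{k+1}-t_k)}$. Its constant term is at least $1$, and $|j_p(t)|\leq1+O(1/p)$ for $t\in\R^4$.
\end{itemize}
\end{proposition}

By Parseval's identity the non-constant coefficients of $j_p$ are $O(p^{-1/2})$. Hence there is an absolute constant $p_0$ such that
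\begin{equation}\label{jlow}
|j_p(t)|\geq 1/2\qquad(p>p_0).
\end{equation}

Put $V=\bigotimes_{p\mid M}V_p$, $V'=\bigotimes_{p\mid M}V'_p$ and $b=\bigotimes_{p\mid M} b_p=\sum_ix_i\otimes y_i$. Fix smooth vectors $x_\infty$ and $W'_\infty$ at the real place. Fix also $\theta\in C_c^\infty(G(\R))$, supported in a small symmetric neighbourhood $\Omega$ of the identity. For $y\in V'$ let $\varphi_y\in\pi$ be the cusp form whose Whittaker function is $W'_\infty\otimes y$ times the normalized spherical functions. For $x\in V$ let $E_t(x)$ be the Eisenstein series attached to $x_\infty\otimes x$ and the spherical vectors.

We define $\Phi:H(\R)\to V$ and $F_t,F_t^\theta:G(\R)\to V^*$ by
$$
\Phi(h)=\sum_i\varphi_{y_i}(h)x_i,\qquad (F_t(g),x)=\frac{E_t(x)(g)}{\sqrt{\dim V}},\qquad
F_t^\theta(g)=\int F_t(gg')\theta(g')\dd g'.
$$
A rational matrix which lies in $G(\Z_p)$ for all $p\mid M$ acts on $V$ and $V^*$. We have $\Phi(\gamma h)=\gamma\Phi(h)$ for $\gamma\in\Gamma'$, and $F_t(\gamma g)=\gamma F_t(g)$ for $\gamma\in\Gamma$.

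Write $Z_\infty(t,s)$ for the real integral at $\Pi_t(\theta)x_\infty\otimes W'_\infty$. By \cite{Ja} it is continuous in $t$ and holomorphic in $\Re s>-1/2$, and it decays rapidly on vertical lines, locally uniformly in $t$. Moreover, for any given $t$ the vectors can be chosen so that $Z_\infty(t,0)\ne0$, if $\theta$ is close enough to a point mass.

For $w\in C_c^\infty(0,\infty)$ define $\tilde w$ by $w(y)=\frac1{2\pi i}\int\tilde w(s)y^s\dd s$.

\begin{lemma}\label{lem-period}
For $\sigma>-1/2$, with suitably normalized Haar measures,
$$
\int_{\Gamma'\backslash H(\R)}(F_t^\theta(h),\Phi(h))\,w(|\det h|)\dd h=\frac1{2\pi i}\int_{(\sigma)}\tilde w(s)I(t,s)\dd s,
$$
where
\begin{align*}
I(t,s)&=\beta(t)Z_\infty(t,s)M^{4s}\prod_{j=1}^4L(\tfrac12+s+it_j,\pi\otimes\omega_j),\\
\beta(t)&=(\dim V)^{-1/2}\prod_{p\mid M}\beta_p(t)\prod_{j<k}L^{(M)}(1+it_j-it_k,\omega_j\bar\omega_k)^{-1}.
\end{align*}
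The superscript $(M)$ means that the Euler factors at $p\mid M$ are omitted.
\end{lemma}

\begin{proof}
Since $b$ is invariant, the left side is $(\dim V)^{-1/2}$ times the integral of $\sum_iE_t(x_i)\varphi_{y_i}\,w(|\det|)$ over $H(\Q)\backslash H(\A)$, with $\Pi_t(\theta)x_\infty$ at the real place. The constant term of $E_t(x_i)$ along the parabolic of type $(3,1)$ is orthogonal to cusp forms on $GL_3$. So the integral unfolds to the Whittaker functions as in the cuspidal case. For large $\sigma$ the formula follows from the Casselman--Shalika formula \cite{CS}, the unramified Rankin--Selberg computation and Proposition~\ref{prop-local}(b). We then move the contour.
\end{proof}

We now introduce the amplifier. For a prime $\ell\nmid M$ let
$$
\Delta_\ell=\{\gamma\in G(\Q):\gamma^{-1}\in M_4(\Z),\ |\det\gamma|=1/\ell\}.
$$
The map $\gamma\mapsto\Lambda=\gamma\Z^4$ identifies $\Delta_\ell/\Gamma$ with the set of lattices $\Z^4+\ell^{-1}\Z z$, where $z\in\mathbb P^3(\F_\ell)$. Let $\Delta^*_\ell$ be the part where $z_4\ne0$ and $(z_1,z_2,z_3)\ne0$. Equivalently, $e_4$ is primitive in $\Lambda$ and $\ell\,{}^te_4$ is primitive in the dual lattice $\Lambda^*$.

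Let $L$ be large with $L\leq M$. Let $\ell$ run over the primes in $[L,2L]$ which do not divide $M$, and let $|a_\ell|=1$. Fix $w\geq0$ with $\sum_Rw(y/R)=1$, where $R$ runs over $2^{\Z}$. Define
\begin{equation}\label{poincare}
\mathcal P_R(g)=\sum_\ell a_\ell\sum_{\gamma\in\Gamma'\backslash\Delta_\ell^*}\gamma^{-1}\int_{H(\R)}\Phi(h)\,w\Bigl(\frac{|\det h|}R\Bigr)\theta(h^{-1}\gamma g)\dd h .
\end{equation}
This function is $V$-valued and $\Gamma$-equivariant. We write $\|\mathcal P_R\|$ for its $L^2$-norm on $\Gamma\backslash G(\R)$, and we set
$$
S_R(t)=\int_{\Gamma\backslash G(\R)}(F_t(g),\mathcal P_R(g))\dd g .
$$
The integral converges absolutely, because $\Phi$ decays rapidly.

\begin{lemma}\label{lem-amp}
We have
\begin{equation}\label{bessel}
\int_{\R^4}|S_R(t)|^2\dd t\ll\|\mathcal P_R\|^2 .
\end{equation}
For $t$ in a fixed compact set we have
\begin{equation}\label{ampid}
\mathcal A(t)I(t,0)=\sum_{1/L\leq R\leq L}S_R(t)+O\left(|\beta(t)|M^{2+\eps}L^2\right),
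\end{equation}
where $\mathcal A$ is a smooth function with
\begin{equation}\label{deriv}
\frac{\partial\mathcal A}{\partial t_1}=i\sum_\ell a_\ell\left(\ell^{3/2+it_1}+O(1)\right)\log\ell .
\end{equation}
\end{lemma}

\begin{proof}
Let $x$ run over an orthonormal basis of $V$. The formula $P_x(g,k)=\langle k^{-1}\mathcal P_R(g),x\rangle$, with $k\in G(\widehat\Z)$, defines a function on $G(\Q)\backslash G(\A)$. We have $\sum_x\|P_x\|^2=\|\mathcal P_R\|^2$ and
$$
S_R(t)=(\dim V)^{-1/2}\sum_x\int E_t(x)P_x .
$$
The spectral decomposition \cite{MW} gives $\int_{\R^4}|\int E_t(x)P_x|^2\dd t\ll\|P_x\|^2$. So \eqref{bessel} follows from Cauchy's inequality.

Unfolding \eqref{poincare} we get
$$
S_R(t)=\sum_\ell a_\ell\int_{\Gamma'\backslash H(\R)}\sum_{\gamma\in\Delta^*_\ell/\Gamma}\left(\gamma F^\theta_t(\gamma^{-1}h),\Phi(h)\right)w\Bigl(\frac{|\det h|}R\Bigr)\dd h .
$$
The sum over all of $\Delta_\ell/\Gamma$ is a Hecke operator, with eigenvalue $\ell^{3/2}\sum_j\omega_{j,\ell}(\ell)^{-1}\ell^{it_j}$. The cosets with $z_4=0$ make up a Hecke operator of $H$. We move it onto $\Phi$, where it has an eigenvalue $c_\ell\ell$ with $|c_\ell|\leq3$. The one remaining coset is that of $\diag(1,1,1,1/\ell)$, a product of central elements of $G$ and $H$. Hence Lemma~\ref{lem-period} gives
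$$
S_R(t)=\frac1{2\pi i}\int_{(\sigma)}\tilde w(s)R^{-s}\mathcal A(t,s)I(t,s)\dd s,
$$
with
$$
\mathcal A(t,s)=\sum_\ell a_\ell\Bigl(\ell^{3/2}\sum_j\omega_{j,\ell}(\ell)^{-1}\ell^{it_j}-c_\ell\,\ell^{1-s}-c'_\ell\,\ell^{3s+i(t_1+\dots+t_4)}\Bigr).
$$
Here $|c'_\ell|=1$, and $c_\ell,c_\ell'$ do not depend on $t$ or $s$. Put $\mathcal A(t)=\mathcal A(t,0)$, so that \eqref{deriv} holds.

On the lines $\sigma=\pm(1/2-\eps)$ we have $\mathcal A(t,s)\ll L^{5/2}$. The convexity bound gives $I(t,s)\ll|\beta(t)|M^{2+\eps}$ there, with rapid decay in $s$. Therefore
$$
S_R(t)\ll|\beta(t)|M^{2+\eps}L^{5/2}\min(R,1/R)^{1/2-\eps}.
$$
By Mellin inversion $\sum_RS_R(t)=\mathcal A(t)I(t,0)$, and \eqref{ampid} follows.
\end{proof}

Our main task is thus the following estimate.

\begin{proposition}\label{prop-norm}
For $1/L\leq R\leq L$ we have
$$
\|\mathcal P_R\|^2\ll M^\eps\left(L^4+L^8M^{-1/2}\right).
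$$
\end{proposition}

\section{A sketch of the proof}\label{sec-sketch}

This section is informal and is not used later. Let $M=p$. The vectors $F_t(h)$ and $\Phi(h)$ have length about one on average, and $V$ has dimension about $p^4$. By Lemma~\ref{lem-period} the average of their pairing has size $|L(1/2,\pi)|^4/p^2$. So Cauchy's inequality gives exactly the convexity bound. For this we need each of the characters $1$ and $\eta$ to occur twice in $\Pi_t$. The twist by $\eta$ costs nothing, since $L(1/2,\pi\otimes\eta)$ is the complex conjugate of $L(1/2,\pi)$.

The vector $\Phi(h)$ lies in a subspace of $V$ of dimension about $p^3$, on which the torus $\diag(1,1,1,a)$ acts by a character. If the convexity bound were attained, then $F_t$ would concentrate on this subspace. Being a Hecke eigenfunction, it would then have noticeable components along $L^4$ translates of the subspace. Weil's bound shows that inner products of unit vectors from two different translates are $O(p^{-1/2})$, apart from exceptional vectors which are fixed by a root group. The Rankin--Selberg method shows that $\Phi$ has mass only $1/p$ on those vectors.

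In this way the $L^4$ diagonal terms and the $L^8$ off-diagonal terms give Proposition~\ref{prop-norm}. The amplifier has size $L^{5/2}$. So with $L=p^{1/8}$ we save $L$ in the eighth power of the $L$-value.

Equidistribution of $F_t$ in $V$ would save $p$, and give the exponent $3/8$. We fall short of this because we add the off-diagonal terms in absolute value.

\section{The local integrals}\label{sec-local}

In this section we prove Proposition~\ref{prop-local}. We work over $\Q_p$ for a prime $p\mid M$. For $a=\diag(p^{-n_1},\dots,p^{-n_4})$ put $\psi_a(u)=\psi(aua^{-1})$. Let $W$ be a Whittaker function fixed by the principal congruence subgroup of level $p$. Then $W(a)=0$ unless $n_i-n_{i+1}\leq1$ for all $i$. In that case $\psi_a$ is a character of $U_4(\F_p)$, and it is non-trivial on the $i$-th simple root group exactly when $n_i-n_{i+1}=1$. The same holds on $H$. The important element is
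$$
a_0=\diag(p^{-2},p^{-1},p^{-1})\in H .
$$
The character $\psi_0=\psi_{a_0}$ of $U_4(\F_p)$ is non-trivial on the first and third simple root groups.

Let $D=(p^2+1)(p^2+p+1)$ be the number of planes in $\F_p^4$. Let $\mathcal I$ be the representation of $G(\F_p)$ induced from the character $(g_1,g_2)\mapsto\eta_p(\det g_2)$ of the parabolic $P$ of type $(2,2)$. It has dimension $D$.

The double cosets $PwU_4$ are indexed by the two-element sets $S=w^{-1}\{3,4\}$. The $i$-th simple root group lies in $w^{-1}Pw$ unless $i\in S$ and $i+1\notin S$. This exception cannot occur for two consecutive $i$. So $\mathcal I$ has the properties listed in Proposition~\ref{prop-local}(a). The exception occurs for both $i=1$ and $i=3$ only when $S=\{1,3\}$. So the $\psi_0$-eigenspace of $\mathcal I$ is a line.

This line is spanned by a function $\phi$ supported on $Pr w_4U_4$, where $r$ is the transposition $(2\,3)$. The support consists of $p^3$ cosets of $P$. We take $\phi(rw_4)=(D/p^3)^{1/2}$, so that $|\phi|=1$. Put
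$$
x_0(g)=p^{-1/2}(\mathcal T\phi)(g),\qquad(\mathcal T\phi)(g)=\sum_{c\in\F_p}\phi(r\,u_{23}(c)g),
$$
where $u_{23}(c)$ is the elementary matrix with entry $c$ at $(2,3)$. The operator $\mathcal T$ intertwines $\Ind(1,1,\eta_p,\eta_p)$ with $\Ind(1,\eta_p,1,\eta_p)$. So $x_0$ may be viewed as a vector in $\Pi_{t,p}$.

We define $V_p$ to be the span of the $G(\F_p)$-translates of $x_0$. It is isomorphic to a subrepresentation of $\mathcal I$. This proves Proposition~\ref{prop-local}(a), and shows that $x_0$ spans the $\psi_0$-eigenspace of $V_p$.

Under the upper left $GL_2(\F_p)$ the function $\phi$ is a Whittaker vector in a copy of $\Ind(1,\eta_p)$. So under this group $x_0$ generates the generic constituent $\tau$ of $\Ind(1,\eta_p)$, which has dimension $p$ or $p+1$.

\begin{lemma}\label{lem-x0}
We have $1/2\leq|x_0|^2\leq1$ and $x_0(w_4)\geq1$.
\end{lemma}

\begin{proof}
For $c\ne0$ the element $ru_{23}(c)w_4$ lies in the open Bruhat cell, where $\phi$ vanishes. So $x_0(w_4)=(D/p^4)^{1/2}\geq 1$.

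If $\eta_p$ is ramified, then $\mathcal T^*\mathcal T=p$ and $|x_0|=1$. Otherwise $\mathcal T$ is self-adjoint with $\mathcal T^2=(p-1)\mathcal T+p$, and $\phi$ is a function on planes. The character $\psi_0$ does not occur in the functions on lines. So $\phi$ sums to zero over the planes containing any given line. Hence the sum of $\phi$ over the planes which meet a given plane $y$ in a line is $-(p+1)\phi(y)$. Each plane lies in $(p+1)^2$ full flags, so $\langle\mathcal T\phi,\phi\rangle=-1/(p+1)$. It follows that $p-1\leq|\mathcal T\phi|^2\leq p$.
\end{proof}

A change of variables in the Jacquet integral gives $|W_{x_0}(a_0)|=\delta_4(a_0)^{1/2}|j_p(t)|$, where
$$
j_p(t)=\int_{U_4(\Q_p)}x_0(w_4u)\overline{\psi_0(u)}\dd u .
$$
Define $u\in V_p$ by $W_x(a_0)=\langle x,u\rangle$ for $x\in V_p$. It is a $\psi_0$-eigenvector, hence a multiple of $x_0$, and
\begin{equation}\label{usize}
|u|^2=\delta_4(a_0)\frac{|j_p(t)|^2}{|x_0|^2}=p^4\delta_3(a_0)\frac{|j_p(t)|^2}{|x_0|^2}.
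\end{equation}

\begin{lemma}\label{lem-j}
The function $j_p$ has the properties stated in Proposition~\ref{prop-local}(b).
\end{lemma}

\begin{proof}
The Jacquet integral stabilizes on a compact subgroup \cite{CS}. So $j_p$ is a polynomial in the variables $z_k=p^{i(t_{k+1}-t_k)}$. Its constant term is the contribution of $U_4(\Z_p)$, which is $x_0(w_4)\geq1$.

To bound the degree, allow $t$ to be complex. For a simple reflection $s_k$, the Jacquet functional on $\Ind(\nu)$ is the Jacquet functional on $\Ind(s_k\nu)$ composed with the standard intertwining operator and multiplied by a local coefficient \cite{Sh}. This coefficient is an abelian $\gamma$-factor. All our characters are tame. So on vectors of level $p$ the resulting operator has matrix entries which are rational functions of $\nu_k(p)/\nu_{k+1}(p)$ of absolutely bounded degree, as one sees on $GL_2$. In the chamber $|z_k|\leq1$ the Jacquet integral of a fixed vector is bounded, and every chamber is reached from this one in at most six steps. Hence along a generic ray $j_p$ grows at most like an absolutely bounded power of $\max_k|z_k|^{\pm1}$. This shows that the degree is $O(1)$.

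Finally, sum \eqref{isom} over an orthonormal basis of $V_p$, and keep only the part $U_3a_0H(\Z_p)$ of the integral \eqref{kir}. This gives
$$
\delta_3(a_0)^{-1}|u|^2\leq\zeta_p(1)^4D .
$$
By \eqref{usize} and Lemma~\ref{lem-x0} we get $|j_p(t)|^2\leq\zeta_p(1)^4Dp^{-4}=1+O(1/p)$.
\end{proof}

We turn to $\pi_p$. For diagonal $a\in H$ define $u'_a\in V'_p$ by $W'(a)=\langle W',u'_a\rangle$ for $W'\in V_p'$, and put $u'=u'_{a_0}$. Let $u''$ be the component of $u'$ which is $\tau^\vee$-isotypic for the upper left $GL_2(\F_p)$.

\begin{lemma}\label{lem-uprime}
We have $|u''|^2\gg\delta_3(a_0)$.
\end{lemma}

\begin{proof}
In case (ii) order the inducing characters so that on units they are $\chi_p,1,\chi_p^2$. Let $y$ be the vector supported on $Bw_3U_3(\Z_p)$, where $B$ is the Borel subgroup, with $y(w_3n)=\overline{\psi_0(n)}$ for $n\in U_3(\Z_p)$. Its Jacquet integral at $a_0$ has modulus $\delta_3(a_0)^{1/2}$, and $|W_y|\ll1$ by \eqref{isom}. Under $GL_2(\F_p)$ it generates $\Ind(1,\chi_p^2)=\tau^\vee$. So $W_y(a_0)=\langle W_y,u''\rangle$, and the claim follows.

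In case (i) the vector $u'$ is fixed by the unipotent radical of type $(2,1)$. The Jacquet module of the Steinberg representation is again Steinberg, so $u''=u'$. Put $a_1=\diag(p^{-2},p^{-1},1)$. Let $P_3\subset H$ be the group of matrices with last row $(0,0,1)$.

The restriction of $V'_p$ to $P_3(\F_p)$ contains the representation induced from a generic character of $U_3(\F_p)$. This has dimension $(p^2-1)(p-1)$ and contains no degenerate character of $U_3(\F_p)$. So for vectors in it only the coset of $a_1$ contributes to \eqref{kir}. Summing over an orthonormal basis we get
$$
p^3\delta_3(a_1)^{-1}|u'_{a_1}|^2\geq(p^2-1)(p-1).
$$

For any unit vector $W'\in V_p'$, Schur orthogonality gives
$$
\int_{U_3\backslash U_3aH(\Z_p)}|W'|^2=\frac{\delta_3(a)^{-1}|u'_a|^2}{\dim V'_p}.
$$
Take $W'$ fixed by the Iwahori subgroup $J$. On $U_3a_1H(\Z_p)$ it is supported on $U_3a_1w_3J$, because $\psi_{a_1}$ is generic. The matrix
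$$
\begin{pmatrix}0&0&1\\p&0&0\\0&p&0\end{pmatrix}
$$
normalizes $J$. Right translation by it therefore preserves $|W'|$, and it maps $U_3a_1w_3J$ into $U_3\,pa_0\,H(\Z_p)$. Hence $\delta_3(a_0)^{-1}|u'|^2\geq\delta_3(a_1)^{-1}|u'_{a_1}|^2\gg1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-local}(b)]
Let $\mathrm{Pr}$ be the projection onto the $H(\F_p)$-invariants of $V_p\otimes V'_p$. Then $|\mathrm{Pr}(x_0\otimes u')|^2$ is the average of $\langle kx_0,x_0\rangle\langle ku',u'\rangle$ over $k\in H(\F_p)$.

The unipotent group of the last column of $G$ acts on $x_0$ by a non-trivial character, whose stabilizer in $H$ is $P_3$. So $\langle kx_0,x_0\rangle=0$ unless $k$ lies in $P_3(\F_p)$, a subgroup of index $p^3-1$. The unipotent radical of $P_3$ fixes both $x_0$ and $u'$. These are Whittaker vectors for $GL_2(\F_p)$ with conjugate characters, and $x_0$ generates $\tau$. By Schur orthogonality and the uniqueness of Whittaker vectors in $\tau$,
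\begin{equation}\label{pr}
|\mathrm{Pr}(x_0\otimes u')|^2=\frac{|x_0|^2|u''|^2}{(p^3-1)\dim\tau}\gg p^{-4}\delta_3(a_0).
\end{equation}
Let $b_p$ be the unit vector in the direction of $\mathrm{Pr}(x_0\otimes u')$. It does not depend on $t$.

Let $x\in V_p$, and suppose that $W_x(ak)\ne0$ with $a=\diag(p^{-n_1},p^{-n_2},p^{-n_3})$ and $k\in H(\Z_p)$. The numbers $n_1-n_2$, $n_2-n_3$, $n_3$ are at most $1$. By part (a) no two consecutive ones equal $1$. So
$$
n_1+n_2+n_3=(n_1-n_2)+2(n_2-n_3)+3n_3\leq4,
$$
with equality only for $a=a_0$.

By \cite{JPSS} the quotient $Z_p(t,s;b_p)/L(1/2+s,\Pi_{t,p}\times\pi_p)$ is a Laurent polynomial $\sum_nc_np^{ns}$. We have just shown that $c_n=0$ for $n>4$, and that
$$
c_4=\delta_3(a_0)^{-1}\langle b_p,u\otimes u'\rangle .
$$
The functions $\widetilde W_x$ also span a space with property (a). So the corresponding quotient $\sum_n\tilde c_np^{ns}$ for the dual data has $\tilde c_n=0$ for $n>4$.

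Each $\pi_p\otimes\omega_j$ has conductor $p^2$. So the local functional equation \cite{JPSS} reads
$$
\sum_n\tilde c_np^{-ns}=\epsilon\,p^{-8s}\sum_nc_np^{ns},\qquad|\epsilon|=1 .
$$
It forces $c_n=0$ for $n<4$. The formula in (b) therefore holds with $\beta_p(t)=c_4$. By \eqref{usize} and \eqref{pr},
$$
|c_4|^2=\delta_3(a_0)^{-2}|\mathrm{Pr}(u\otimes u')|^2\gg|j_p(t)|^2 .
$$
Together with Lemma~\ref{lem-j} this proves the proposition.
\end{proof}

\section{Estimating character sums}\label{sec-char}

Let $A=\{\diag(1,1,1,a):a\in\F_p^\times\}$. For a row $\mu$ and a column $m$ in $\F_p^3$ put
$$
Q_\mu=\frac1p\sum_{c\in\F_p}\begin{pmatrix}1_3&0\\c\mu&1\end{pmatrix},\qquad
Q_m=\frac1p\sum_{c\in\F_p}\begin{pmatrix}1_3&cm\\0&1\end{pmatrix},
$$
the sums being taken in the group algebra. In a unitary representation of $G(\F_p)$ these are orthogonal projections which commute with $A$. For $\mu=0$, or $m=0$, the projection is the identity.

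For $\xi\in G$ let $\mu(\xi)$ consist of the first three entries of the last row of $\xi$. Let $m(\xi)$ consist of the first three entries of the last column of $\xi^{-1}$.

\begin{lemma}\label{lem-angle}
Let $x,x'$ be vectors in a unitary representation of $G(\F_p)$ on which $A$ acts by the same character $\alpha$. Let $\xi\in G(\F_p)$ satisfy $\xi_{44}(\xi^{-1})_{44}\ne0$. Then, with an absolute constant $C$,
$$
|\langle\xi x,x'\rangle|\leq Cp^{-1/2}|x||x'|+|Q_{\mu(\xi)}x|\,|Q_{\mu(\xi^{-1})}x'| .
$$
The same holds with $m$ in place of $\mu$.
\end{lemma}

\begin{proof}
Put $v=e_4$, $\nu={}^te_4$, $v'=\xi^{-1}v$ and $\nu'=\nu\xi$. Then $A=\{1+(a-1)v\nu\}$, and $\xi^{-1}x'$ is an $\alpha$-eigenvector of $A'=\{1+(a-1)v'\nu'\}$. Put $\lambda=(\nu v')(\nu'v)$, which is non-zero by assumption.

We shall find a group containing $A$ and $A'$, and a normal subgroup $N$ of it, with two properties. First, $N$ contains the two root groups attached to $\xi$, and the $\xi^{-1}$-conjugates of the two attached to $\xi^{-1}$. Secondly, in each irreducible representation which is non-trivial on $N$, unit $\alpha$-eigenvectors of $A$ and of $A'$ have inner product $O(p^{-1/2})$. The lemma follows from this on splitting off the $N$-fixed vectors.

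\emph{The case $\lambda\ne1$.} Here $\F_p^4$ is the direct sum of the plane $\langle v,v'\rangle$ and $\ker\nu\cap\ker\nu'$. We take the group $GL_2$ of this plane, and $N=SL_2$. The first property is clear. In a suitable basis $A=\{\diag(a,1)\}$ and $A'=gAg^{-1}$. Since $\lambda\ne0,1$, the four points of $\mathbb P^1(\F_p)$ fixed by $A$ or by $A'$ are distinct. So all entries of $g$ are non-zero.

Consider first a constituent of a principal series, realized on homogeneous functions on $\F_p^2\setminus\{0\}$. The $\alpha$-eigenspace of $A$ in the principal series is spanned by one function $\chi_1(l_1)\chi_2(l_2)$ and possibly by point masses at the fixed points. Here $\chi_1,\chi_2$ are multiplicative characters, and $l_1,l_2$ are linear forms vanishing at the fixed points. The same holds for $A'$, with forms $l_1',l_2'$. Every normalized inner product involving a point mass is $O(p^{-1/2})$. The remaining one is
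$$
\frac1{p-1}\sum_{\mathbb P^1(\F_p)}\chi_1(l_1/l_1')\chi_2(l_2/l'_2).
$$
By Weil's bound \cite{We} this is $O(p^{-1/2})$ unless $\chi_1=\chi_2=1$. In that event the function is within $O(p^{-1/2})$ of a constant, and the constants form a one-dimensional constituent. The other constituent is orthogonal to it, so there too we get $O(p^{-1/2})$.

Next consider the cuspidal representation attached to a character $\vartheta\ne\vartheta^p$ of $\F_{p^2}^\times$. The $\alpha$-eigenspace of $A$ is a line. So the inner product is, up to a unit, the average over $a$ of $\bar\alpha(a)$ times the trace of $g\diag(a,1)$ in the representation. At a non-central $k$ this trace is $-\sum\vartheta(z)$, summed over $z\in\F_{p^2}$ with $\operatorname{Tr}z=\operatorname{tr}k$ and $\mathrm Nz=\det k$. We are thus led to
$$
\frac1{p-1}\sum_{\mathrm N(c_1z-1)=1-c_1c_2}\Theta(z),\qquad\Theta=\vartheta\cdot(\bar\alpha\circ\mathrm N)\ne1,
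$$
where $c_1=g_{11}/\det g$, $c_2=g_{22}$ and $c_1c_2\ne0,1$. The circle of summation does not pass through $0$.

Fix $z_0$ of norm $1-c_1c_2$ and $\zeta\in\F_{p^2}\setminus\F_p$. All points of the circle but one are given by
$$
c_1z=1+z_0\frac{y+\zeta}{y+\zeta^p}=(1+z_0)\frac{y+\zeta_1}{y+\zeta^p},\qquad y\in\F_p,
$$
and $\zeta_1\notin\F_p\cup\{\zeta,\zeta^p\}$. The sum $\sum_y\Theta(y+\zeta_1)\bar\Theta(y+\zeta^p)$ is the sum over monic linear polynomials of a non-trivial Dirichlet character of $\F_p[X]$, to a modulus of degree four. It is at most $3\sqrt p$ by \cite{We}.

\emph{The case $\lambda=1$.} After rescaling, $v'=v+m$ and $\nu'=\nu+\mu$, where $\nu m=\mu v=\mu m=0$. Put $X_1=m\nu$ and $X_2=v\mu$, so that $X_1^2=X_2^2=X_2X_1=0$. Let
$$
N=1+\F_pX_1+\F_pX_2+\F_pX_1X_2 .
$$
The four root groups are generated by $1+X_i$ and $1+X_i+X_1X_2$, so they lie in $N$. Conjugation by $A$ multiplies $X_1$ by $a^{-1}$ and $X_2$ by $a$. Also $A'=nAn^{-1}$ with $n=(1+X_1)(1-X_2)$. We take the group $AN$.

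Consider an irreducible representation which is non-trivial on $N$. If it is trivial on $1+\F_pX_1X_2$, then it is induced from a non-trivial character of $N$, on which $A$ acts freely. The inner product is then $(p-1)^{-1}\sum_ae((c_1a+c_2\bar a)/p)$ with $(c_1,c_2)\ne(0,0)$, and this is $O(p^{-1/2})$.

Otherwise it is a Schr\"odinger representation on functions on $\F_p$. Here $A$ acts by dilations times a character, and $n$ acts by a non-trivial translation followed by a non-trivial additive character. The eigenspace is spanned by a multiplicative character $\chi_1$ and possibly by the point mass at $0$. The point mass contributes $O(p^{-1/2})$. So does
$$
\frac1{p-1}\sum_y\chi_1(y+c_1)\bar\chi_1(y)e(c_2y/p),\qquad c_1c_2\ne0,
$$
again by \cite{We}.
\end{proof}

\section{The norm of $\mathcal P_R$}\label{sec-norm}

Let $H^1=\{h\in H(\R):|\det h|=1\}$. For $n\mid M$ and an integral row $\mu$, let $Q_{n,\mu}$ be the operator on $V$ which is $Q_\mu$ at each $p\mid n$ and the identity at the other primes. Define $Q_{n,m}$ in the same way for integral columns $m$. The following bound is proved in Section~\ref{sec-rs}.

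\begin{proposition}\label{prop-mass}
For $n\mid M$ we have
$$
\int_{\Gamma'\backslash H^1}\Bigl(\sum_{\mu\ne0}\frac{|Q_{n,\mu}\Phi(h)|^2}{|\mu h|^{3+\eps}}+\sum_{m\ne0}\frac{|Q_{n,m}\Phi(h)|^2}{|h^{-1}m|^{3+\eps}}\Bigr)\dd h\ll\frac{M^{2\eps}}n .
$$
\end{proposition}

For $h\in H^1$ let $Y=Y(h)\gg1$ be the largest of the numbers $|\mu h|^{-1}$ and $|h^{-1}m|^{-1}$, with $\mu,m\neq 0$. The case $n=1$ gives
\begin{equation}\label{height}
\int_{\Gamma'\backslash H^1}Y^3|\Phi|^2\ll M^\eps .
\end{equation}
By Minkowski's theorem on successive minima,
\begin{equation}\label{count}
\#\{m:|h^{-1}m|\leq r\}+\#\{\mu:|\mu h|\leq r\}\ll\max(1,r)^3\,Y .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop-norm}]
We open the square in \eqref{poincare}. A pair $\gamma\in\Delta^*_\ell$, $\gamma'\in\Delta^*_{\ell'}$ contributes inner products $\langle\xi\Phi(h),\Phi(h')\rangle$ with $\xi=\gamma'\gamma^{-1}$. Write
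$$
\xi^{-1}e_4=\frac1\ell\binom md,\qquad{}^te_4\,\xi=\frac1{\ell'}(\mu,d'),\qquad\Lambda=\gamma\Z^4 .
$$
Then $m,\mu,d,d'$ are integral, and
\begin{equation}\label{cond}
\frac1\ell\binom md\in\Lambda,\qquad(\mu,d')\in\Lambda^*,\qquad\mu m+dd'=\ell\ell' .
\end{equation}

Put $k=(M,dd')$. We define a quadratic form $q_\xi$ on $V$ as follows. If $\mu\ne0$, let
$$
q_\xi(x)=\sum_{n\mid M}\Bigl(\frac{kn}M\Bigr)^{1/2}|Q_{n,\mu}x|^2 .
$$
If $\mu=0$ and $m\ne0$, use $m$ in place of $\mu$. If $\mu=0$ and $m=0$, let $q_\xi(x)=|x|^2$. The matrices $\xi$ and $\xi^{-1}$ fall under the same case, and they have the same $k$. We claim that
\begin{equation}\label{pair}
|\langle\xi\Phi(h),\Phi(h')\rangle|\ll M^\eps\left(q_\xi(\Phi(h))+q_{\xi^{-1}}(\Phi(h'))\right).
\end{equation}

The group $A$ lies in the product of the centres of $G$ and $H$. So $\Phi$ takes its values in a tensor product of $A$-eigenspaces. Suppose $\mu\ne0$. For $p\nmid k$, Lemma~\ref{lem-angle} shows that the form $\langle\xi x,x'\rangle$ on the eigenspace at $p$ has norm $O(1)$ with respect to the inner products given by $p^{-1/2}+Q_{\mu(\xi)}$ and $p^{-1/2}+Q_{\mu(\xi^{-1})}$. For $p\mid k$ it has norm at most $1$ with respect to the original inner product. Such norms multiply under tensor products. Expanding the product over $p$ we get \eqref{pair}. The second case is the same, and the third is trivial.

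By symmetry it is enough to treat the first term in \eqref{pair}. The integral over $h'$ is then $O(1)$, and it vanishes unless $\gamma'g\in H(\R)\Omega$. We unfold the sum over $\gamma$ and arrive at
\begin{equation}\label{schur}
\|\mathcal P_R\|^2\ll M^\eps\int_{\Gamma'\backslash H(\R)}w\Bigl(\frac{|\det h|}R\Bigr)\sum_{\ell,\ell'}\ \sum_{\gamma\in\Delta^*_\ell/\Gamma}\ \sum_{\substack{\gamma'\in\Gamma'\backslash\Delta^*_{\ell'}\\\xi h\in H(\R)\Omega^2}}q_\xi(\Phi(h))\dd h .
\end{equation}

Given $\ell,\ell'$ and $\gamma$, the coset $\Gamma'\gamma'$ is determined by $m,\mu,d,d'$. Indeed these determine $v'=\gamma'^{-1}e_4$ and the primitive row $\nu'=\ell'\,{}^te_4\gamma'$. The lattice $\gamma'^{-1}\Z^4$ equals $\Z v'\oplus(\Z^4\cap\ker\nu')$, because the first is contained in the second and both have index $\ell'$ in $\Z^4$. So two possible matrices $\gamma'$ differ on the left by an element of $\Gamma$ which fixes $e_4$ and ${}^te_4$.

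If $\xi h\in H(\R)\omega$ with $\omega\in\Omega^2$, then $\xi^{-1}e_4=h\omega^{-1}e_4$ and ${}^te_4\xi h={}^te_4\omega$. Rescale $h$ so that it lies in $H^1$, which does not change $\Phi(h)$, and put $\rho=R^{1/3}$. As $\Omega$ is small, we obtain
\begin{equation}\label{sizes}
|h^{-1}m|\ll L\rho,\qquad|\mu h|\ll L/\rho,\qquad|d-\ell|\leq\ell/4,\qquad|d'-\ell'|\leq\ell'/4 .
\end{equation}
In particular $dd'\ne0$. It remains to sum over the tuples $(\ell,\ell',\Lambda,m,\mu,d,d')$ which satisfy \eqref{cond} and \eqref{sizes}.

\emph{The terms with $\mu\ne0$.} We fix $\mu$ and count the tuples with the weight $k^{1/2}$.

Suppose that $\ell$ does not divide the vector $(m,d)$. Then $m,d,d'$ determine $\ell\ell'$, and together with $\ell$ they determine $\Lambda$. We have $\sum_{d,d'\asymp L}(M,dd')^{1/2}\ll M^\eps L^2$. By \eqref{count} these tuples have total weight $\ll M^\eps L^2(L\rho)^3Y$.

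Otherwise $d=\ell$ and $m=\ell m_0$, with $|h^{-1}m_0|\ll\rho$. Now $m_0,\ell,d'$ determine $\ell'$. If $\ell\nmid d'$, the condition $(\mu,d')\in\Lambda^*$ leaves $O(L^2)$ lattices $\Lambda$. If $\ell\mid d'$, there are $O(L^3)$ lattices, but only $O(1)$ values of $d'$ for each $\ell$, and $k\ll1$. So these tuples have total weight $\ll M^\eps L^4\max(1,R)Y$.

Since $R\geq1/L$, both weights are $\ll M^\eps L^5RY$. Therefore the terms with $\mu\ne0$ contribute
$$
\ll M^{\eps-1/2}L^5R\sum_{n\mid M}n^{1/2}\int_{\Gamma'\backslash H^1}Y\sum_{0<|\mu h|\ll L/\rho}|Q_{n,\mu}\Phi(h)|^2\dd h
$$
to \eqref{schur}. By Cauchy's inequality the integral is at most
$$
\Bigl(\int Y^2\sum_{|\mu h|\ll L/\rho}|\Phi|^2\Bigr)^{1/2}\Bigl(\int\sum_{0<|\mu h|\ll L/\rho}|Q_{n,\mu}\Phi|^2\Bigr)^{1/2}\ll M^\eps\frac{L^3}{Rn^{1/2}} .
$$
Here we used \eqref{count} and \eqref{height} in the first factor, and Proposition~\ref{prop-mass} in the second. The contribution is thus $\ll M^{\eps-1/2}L^8$.

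\emph{The terms with $\mu=0$.} As $(0,d')\in\Lambda^*$ and $\gamma\in\Delta_\ell^*$, we have $\ell\mid d'$. From $dd'=\ell\ell'$ and $d>1$ we get $d'=\ell$ and $d=\ell'$. In particular $k=1$.

For each $m$ there are $O(L^2)$ tuples in which $\ell$ does not divide $(m,d)$. For each $m_0$ there are $O(L^4)$ tuples with $(m,d)=\ell(m_0,1)$, and then $Q_{n,m}=Q_{n,m_0}$. So by Proposition~\ref{prop-mass} the terms with $m\ne0$ contribute
$$
\ll M^{\eps-1/2}\left(L^2(L\rho)^3+L^4\rho^3\right)\ll M^{\eps-1/2}L^6 .
$$
The $O(L^4)$ terms with $m=0$ contribute $\ll M^\eps L^4$ by \eqref{height}. The proposition follows.
\end{proof}

\section{Choosing the amplifier: the final bound}\label{sec-final}

We now deduce Theorem~\ref{mthm}. Put
$$
\mathcal M=\max_{|y|\leq T}|L(\tfrac12+iy,\pi)|,
$$
and suppose, as we may, that $\mathcal M\geq10$. The function $L(1/2+iy,\pi)$ is entire, and it is $\ll M^{O(1)}$ on the disc $|y|\leq4T$. So on $[-T,T]$ it differs by at most $1$ from a Taylor polynomial of degree $O(\log M)$. By Markov's inequality for the derivative of a polynomial, there is an interval $\mathcal J\subset[-T,T]$ of length $\asymp(\log M)^{-2}$ on which $|L(1/2+iy,\pi)|\geq\mathcal M/2$.

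Let $\mathcal B=\mathcal J\times(-\mathcal J)\times\mathcal J\times(-\mathcal J)$. Since $\pi\otimes\eta=\tilde\pi$, we have
$$
\prod_{j=1}^4|L(\tfrac12+it_j,\pi\otimes\omega_j)|\gg\mathcal M^4\qquad(t\in\mathcal B).
$$
By compactness there is a finite list of data $(x_\infty,W'_\infty,\theta)$, depending only on $\kappa$ and $T$, one of which gives $|Z_\infty(t,0)|\gg1$ on $\mathcal B$. We fix this one. We also fix $y_0\in\mathcal J$, and take
$$
a_\ell=\ell^{-iy_0},\qquad L=M^{1/8}.
$$

\begin{lemma}\label{lem-good}
There is a set $\mathcal B^\star\subset\mathcal B$ of measure $\gg M^{-\eps}$ on which
$$
|\beta(t)|\gg M^{-2-\eps}\qquad\text{and}\qquad|\mathcal A(t)|\gg M^{-\eps}L^{5/2}.
$$
\end{lemma}

\begin{proof}
For a Dirichlet character $\omega$ modulo $M$ and $0<|y|\leq2T$ we have $L^{(M)}(1+iy,\omega)\ll M^\eps/|y|$. So Proposition~\ref{prop-local} and \eqref{jlow} give $|\beta(t)|\gg M^{-2-\eps}|\mathcal G(t)|$, where
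$$
\mathcal G(t)=\prod_{j<k}(t_j-t_k)\prod_{p\mid M,\ p\leq p_0}j_p(t).
$$

The function $\mathcal G$ lies in a fixed finite-dimensional, translation invariant space of exponential polynomials. Its coefficients are $O(1)$. One of them has modulus at least $1$, because the product of the $j_p$ has constant term at least $1$. In such a space the derivatives up to some fixed order at a point define a norm, uniformly for points in a compact set. Hence $\max_{\mathcal B}|\mathcal G|\gg(\log M)^{-O(1)}$. The derivatives of $\mathcal G$ are bounded. So $\mathcal B$ contains a cube of side $r\gg(\log M)^{-O(1)}$ on which $|\mathcal G|\gg r$.

On this cube $a_\ell\ell^{it_1}=1+O(1/\log M)$. By \eqref{deriv} the imaginary part of $\partial\mathcal A/\partial t_1$ is positive and $\gg L^{5/2}$. Therefore $|\mathcal A(t)|\gg rL^{5/2}$ on at least half of the cube.
\end{proof}

For $t\in\mathcal B^\star$ we divide \eqref{ampid} by $\beta(t)$ and obtain
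$$
L^{5/2}\mathcal M^4\ll M^{2+\eps}\Bigl(L^2+\sum_{1/L\leq R\leq L}|S_R(t)|\Bigr).
$$
We square this and integrate over $\mathcal B^\star$. By \eqref{bessel} and Proposition~\ref{prop-norm},
$$
\mathcal M^8\ll M^{4+\eps}\left(\frac1L+\frac{L^3}{M^{1/2}}\right)\ll M^{4-\frac18+\eps}.
$$
This is the bound of Theorem~\ref{mthm}. It remains to prove Proposition~\ref{prop-mass}.

\section{A Rankin--Selberg estimate}\label{sec-rs}

We begin with a local computation. The projections act on the first factor of $V_p\otimes V'_p$.

\begin{lemma}\label{lem-trace}
For non-zero $\mu$ and $m$ in $\F_p^3$ we have $|Q_\mu b_p|^2\leq1/p$ and $|Q_mb_p|^2\leq1/p$.
\end{lemma}

\begin{proof}
As $b_p$ is $H(\F_p)$-invariant, $|Q_\mu b_p|^2$ is the same for all $\mu\ne0$. So we may average over $\mu$. Decompose $V_p$ under the unipotent group $U^-\cong\F_p^3$ of the last row. On the eigenspace of a non-trivial character, the average of $Q_\mu$ is the scalar $(p^2-1)/(p^3-1)\leq1/p$.

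Suppose that $b_p$ had a non-zero $U^-$-fixed component. Then the $U^-$-fixed vectors in $V_p$ would contain the dual of $V'_p$, which is generic. So a character of the maximal unipotent group $U_3U^-$ which is non-trivial on two adjacent simple root groups would occur in $V_p$. This contradicts Proposition~\ref{prop-local}(a). The proof for $m$ is the same, with the unipotent group of the last column.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-mass}]
Put $s=1+\eps/3$ and $\mu_0=(0,0,1)$. Consider first the primitive $\mu$. These are the rows $\mu_0\gamma$ with $\gamma\in P_3(\Z)\backslash\Gamma'$, and $|Q_{n,\mu_0\gamma}\Phi(h)|=|Q_{n,\mu_0}\Phi(\gamma h)|$. So their contribution unfolds to
$$
\int_{P_3(\Z)\backslash H^1}|Q_{n,\mu_0}\Phi(h)|^2|\mu_0h|^{-3s}\dd h .
$$

Write $Q_{n,\mu_0}b=\sum_ix'_i\otimes y'_i$ with orthonormal $x'_i$. Then $|Q_{n,\mu_0}\Phi|^2=\sum_i|\varphi_{y'_i}|^2$, and as a function on $H(\A)$ this sum is right invariant under $P_3(\widehat\Z)$. By Lemma~\ref{lem-trace} we have $\sum_i|y'_i|^2\leq1/n$.

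Let $W_i$ be the global Whittaker function of the cusp form $\varphi_{y'_i}$. We apply the Iwasawa decomposition at the real place and Parseval's identity on $P_3(\Q)\backslash P_3(\A)$. The last integral becomes a constant times
$$
\int_{O(3)}\int_{U_2(\A)\backslash GL_2(\A)}\sum_i|W_i(\diag(g,1)k)|^2|\det g|^{s-1}\dd g\dd k .
$$

This integral factors over the places. The real place gives $O(1)$. A prime $p\nmid M$ gives $L(s,\pi_p\times\tilde\pi_p)/\zeta_p(3s)$, and by Deligne's bound the product of these is at most $\zeta(s)^9$. At $p\mid M$ the functions in $V'_p$ vanish at $\diag(g,1)$ unless $|\det g|\leq p^3$, by the remark at the start of Section~\ref{sec-local}. So by \eqref{kir} these primes together give at most
$$
M^{3(s-1)}\sum_i|y'_i|^2\leq M^\eps/n .
$$
Hence the primitive $\mu$ contribute $\ll M^\eps/n$.

If $\mu$ is $c$ times a primitive row $\mu_1$, then $Q_{n,\mu}=Q_{n/(n,c),\mu_1}$. Since $\sum_c(n,c)c^{-3}\ll1$, the same bound holds for the sum over all $\mu\ne0$.

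For the sum over $m$ we replace $h$ by ${}^th^{-1}$. This turns the forms $\varphi_y$ into cusp forms in $\tilde\pi$, and their Whittaker functions $W$ into $\widetilde W$. The local norms \eqref{kir} are unchanged. So the argument above applies, with the second bound of Lemma~\ref{lem-trace} in place of the first.
\end{proof}

\end{document}
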